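\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cJ}{\mathcal J}
\numberwithin{equation}{section}

\title{Kadison--Singer Beyond Independence:\\
A Matrix Local Lemma and the Paving of Graph Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A set $S$ of vertices in a weighted graph is $\varepsilon$-light if the
Laplacian of the edges inside $S$ is at most $\varepsilon$ times the Laplacian
$L$ of the graph. Spielman showed that every $n$-vertex graph has such a set of
size $\Omega(\varepsilon n)$. The corresponding paving problem asks whether all
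the vertices can be split into a number of light sets that depends only on
$\varepsilon$. We solve it with the optimal order $O(1/\varepsilon)$. In fact,
for every $r$ there is a partition $S_1,\ldots,S_r$ with
\[
 L_{S_1}+\cdots+L_{S_r}\preceq \frac Cr\,L,
\]
where $C$ is an absolute constant.

The left side is quadratic in the colors of the vertices, so theorems on
independent sums do not apply to it. We prove a Kadison--Singer theorem for
arbitrary matrix-valued functions with bounded differences. From it we derive a
matrix local lemma, which extends the theorem of Marcus, Spielman, and
Srivastava to sums of locally dependent positive matrices.

The proof uses the free-probability potential of Kathuria's walk for Weaver's
problem, with a nonlinear center. The extra curvature has zero diagonal, and
Bessel's inequality shows that the concavity of the source absorbs it. Vertices
of large leverage are handled by a decomposition into layers whose errors add
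up to a constant.
\end{abstract}

\section{Introduction}
Let $G=(V,E,w)$ be a graph with $n$ vertices and positive edge weights. For
$S\subseteq V$ put
\[
 L_S=\sum_{uv\in E:\ u,v\in S}w_{uv}(e_u-e_v)(e_u-e_v)^T,\qquad L=L_V .
\]
The set $S$ is \emph{$\varepsilon$-light} if $L_S\preceq\varepsilon L$. This is
a spectral relaxation of being an independent set. Spielman proved that there is
always an $\varepsilon$-light set with at least $c\varepsilon n$ vertices, for
an absolute $c>0$ \cite[Problem~6]{firstproof}; see \cite{openai} for another
solution. Removing such sets one after another splits $V$ into
$O(\varepsilon^{-1}\log n)$ light sets.

The \emph{paving problem for Laplacians} asks whether the dependence on $n$ can
be removed. It is related to Spielman's theorem as Anderson's paving problem
\cite{anderson} is related to the subset theorem of Bourgain and Tzafriri
\cite{bt}. Ordinary paving bounds an error by a multiple of the identity, whereas
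here the error must be small relative to $L$ in every direction. We know of no
printed statement of this question, and of no earlier bound better than the
logarithmic one.

\begin{theorem}[Paving a Laplacian]\label{thm:main}
There is an absolute constant $C$ such that, for every weighted graph and every
integer $r\ge1$, there is a partition $V=S_1\cup\cdots\cup S_r$ with
\[
 \sum_{j=1}^rL_{S_j}\preceq\frac Cr\,L .
\]
More generally, if each vertex has its own list of $r$ colors, the vertices can
be colored from their lists so that the monochromatic edges have Laplacian at
most $(C/r)L$.
\end{theorem}

Thus $\lceil C/\varepsilon\rceil$ light sets suffice. Deleting the
monochromatic edges also shows that every graph has an
$O(1/\varepsilon)$-colorable subgraph $H$, with unchanged edge weights, such
that $(1-\varepsilon)L\preceq L_H\preceq L$. The order $1/r$ is optimal. In the
complete graph with $n>r$, some class has $t\ge\max\{2,n/r\}$ vertices. On a
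vector of sum zero supported in that class, the two quadratic forms have ratio
$t/n$.

Theorem~\ref{thm:main} rests on two general results. All random variables in
this paper take finitely many values, and an \emph{outcome} is a joint value of
positive probability.

\begin{theorem}[A matrix local lemma]\label{thm:local}
Let $X_1,\ldots,X_n$ be independent. Let $(Y_e)$ be a finite family of positive
semidefinite random matrices, where $Y_e$ is a function of the variables indexed
by a set $V_e$ of size at most $k$. Suppose that
\[
 \Bigl\|\sum_e\E Y_e\Bigr\|\le\delta,\qquad
 \sum_{e:\ i\in V_e}\E\Tr Y_e\le\delta\quad\text{for every }i .
\]
Then some outcome satisfies $\|\sum_eY_e\|\le C_k\delta$, where
$C_k=3(200k2^k)^{3k}$.
\end{theorem}

For $k=1$ this is, up to the constant, the main theorem of Marcus, Spielman, and
Srivastava \cite{mss} in its higher-rank form \cite{cohen,branden}. Now let
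$Y_e$ be the indicator of a bad event times the $e$th diagonal matrix unit. If
$C_k\delta<1$, the conclusion says that no bad event occurs. This is the
Lov\'asz local lemma \cite{el} for events of bounded arity, with a worse
constant.

\begin{theorem}[Bounded differences without a dimension factor]\label{thm:bd}
Let $X_1,\ldots,X_n$ be independent and let $F$ be a function of them with
Hermitian matrix values. Let $B_i\succeq0$ satisfy $F(x)-F(x')\preceq B_i$
whenever $x$ and $x'$ differ only in coordinate $i$. Then some outcome satisfies
\[
 \|F-\E F\|\le45\,\Bigl\|\sum_i\Tr(B_i)B_i\Bigr\|^{1/2}.
\]
\end{theorem}

Weaver's bound is the case $F(s)=\sum_is_iv_iv_i^*$. The trace cannot be
replaced by the operator norm: the diagonal matrix
$F(s)=\diag(\langle s,t\rangle)_{t\in\{-1,1\}^n}$ has mean zero and norm $n$ at
every sign vector, although each $B_i$ can be taken to be $2I$.

\subsection{The idea of the proof}
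Suppose first that the variables are signs, and extend $F$ to a multi-affine
function $M$ on the cube. We add to $M(x)$ a source that vanishes at the
vertices, and minimize a soft upper spectral edge of the sum. If a coordinate of
the minimizer is fractional, then it cannot be moved to an endpoint for free.
This bounds its probe, and the probe bounds give a direction of negative
curvature. So the minimum is attained at a vertex.

For nonlinear $F$ the Hessian of $M$ enters the curvature. It can be far larger
than the concavity of the source, so it cannot be bounded in each direction. It
has zero diagonal, however, and the covariance over which we average is close to
the identity in Hilbert--Schmidt norm. Only the difference of these two
covariances meets the Hessian. Bessel's inequality on the biased cube gives the
matching Hilbert--Schmidt bound.

To prove the local lemma we give every variable a long list of values and halve
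the lists repeatedly. An extra diagonal block records the trace load of each
variable, and the losses form a geometric series.

A graph need not satisfy the trace hypothesis, because one vertex can carry a
large total leverage. We therefore color in layers, starting with such vertices.
There can be $\log n$ layers. The edges inside a small vertex set span a small
subspace, and this lets us give the layers matrix budgets whose sum is at most
$3L$.

\subsection{The free potential and its nonlinear center}
Three ingredients come from Kathuria \cite{kathuria2}: the potential based on
Lehner's formula \cite{lehner} with a covariance that vanishes at the endpoints;
the alternative between an outward move and negative curvature; and the average
over an orthogonal projection onto compatible pairs of movements and responses.
In place of his Tsallis regularizer and smoothed profile we use a trace penalty
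and a square-root profile, both of which appear in Song and Yue \cite{songyue}.
The treatment of the nonlinear center, the local lemma, and the layer
decomposition are the contributions of this paper. Everything needed from the
potential is proved below.

\subsection{Related results}
For linear $F$, dimension-free discrepancy bounds are given in \cite{mss,kls}.
Polynomial-time algorithms and higher-rank versions appear in
\cite{ej,kathuria2,songyue,jss,kathuria3}. Anari and Oveis Gharan \cite{aog}
allow strongly Rayleigh dependence among the coefficients of a linear sum.
Matrix bounded-difference inequalities \cite{tropp,pmt} treat nonlinear
functions at typical outcomes and lose the square root of the logarithm of the
dimension. Discrepancy for nonlinear scalar set functions is studied in
\cite{dlf,hmms}. Repeated halving with summable losses is a classical device;
see for example \cite{alon}.

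Our theorems are existence statements, and we make no claim about running time.
The proof gives $C<10^{22}$ in Theorem~\ref{thm:main}. We have not tried to
reduce this constant.

\paragraph{Reading order.}
Sections~\ref{sec:potential}--\ref{sec:curvature} treat functions of signs.
Section~\ref{sec:lists} deduces Theorems~\ref{thm:bd} and~\ref{thm:local}.
Section~\ref{sec:layers} proves Theorem~\ref{thm:main} in a form that also
covers hypergraphs.

\section{The potential and its minimizer}\label{sec:potential}
The next three sections prove the following statement. Expectations in it refer
to uniform signs.

\begin{proposition}[Functions of signs]\label{prop:signs}
Let $F$ map $\{-1,1\}^n$ to the Hermitian $m\times m$ matrices. Let
$B_i\succeq0$ satisfy $F(s)-F(s')\preceq2B_i$ whenever $s,s'$ differ only in
coordinate $i$, and put $\sigma^2=\|\sum_i\Tr(B_i)B_i\|$.
\begin{enumerate}
\item[(i)] Some $s$ satisfies
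$\lambda_{\max}(F(s))\le\lambda_{\max}(\E F)+18\sigma$.
\item[(ii)] Some $s$ satisfies $\|F(s)-\E F\|\le26\sigma$.
\end{enumerate}
\end{proposition}

The hypothesis is symmetric in $s,s'$, so it also gives the lower bound $-2B_i$.
If $B_i=0$, then $F$ does not depend on $s_i$. We discard such coordinates.

\subsection{Center, source, and profile}
For $x\in[-1,1]^n$, let $\E_x$ denote expectation over independent signs with
means $x_i$. The \emph{center} is $M(x)=\E_xF$. It is affine in each
coordinate. Put $\omega_i=1-x_i^2$, and call $i$ \emph{live} if $\omega_i>0$.

\begin{lemma}[Derivatives of the center]\label{lem:center}
We have $-B_i\preceq\partial_iM(x)\preceq B_i$. For $S\succeq0$, the real
symmetric matrix $W_{ij}=\Tr(S\,\partial_i\partial_jM(x))$ satisfies
\begin{equation}\label{eq:bessel}
 W_{ii}=0,\qquad \sum_j\omega_jW_{ij}^2\le\Tr(SB_i)^2 .
\end{equation}
\end{lemma}
\begin{proof}
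Let $F_i(s)$ be half the difference between the values of $F$ at $s_i=1$ and at
$s_i=-1$. Then $-B_i\preceq F_i\preceq B_i$ and $\partial_iM=\E_xF_i$. This
proves the first claim. The function $F_i$ does not depend on $s_i$, so
$W_{ii}=0$.

The scalar function $\varphi=\Tr(SF_i)$ satisfies $|\varphi|\le\Tr(SB_i)$. For
live $j$, the variables $(s_j-x_j)/\sqrt{\omega_j}$ are orthonormal under
$\E_x$, and
\[
 \E_x[\varphi\,(s_j-x_j)]=\omega_j\,\partial_j\E_x\varphi=\omega_jW_{ij}.
\]
Bessel's inequality gives $\sum_j\omega_jW_{ij}^2\le\E_x\varphi^2$.
\end{proof}

Set $K=80$ and fix $\theta>0$. The profile and the source are
\[
 c(t)=K\sqrt{1-t^2},\qquad
 \Omega_x(Z)=\sum_ic(x_i)\Tr(B_iZ)B_i .
\]
The map $\Omega_x$ preserves positivity and is self-adjoint for the trace
pairing. A triple $(x,Z,\lambda)$ with $x\in[-1,1]^n$, $Z\succ0$, and
$\lambda\in\R$ is \emph{feasible} if
\begin{equation}\label{eq:feasible}
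 M(x)+Z^{-1}+\Omega_x(Z)\preceq\lambda I .
\end{equation}
Its \emph{cost} is $\lambda+\theta\Tr Z$. For fixed $x$ and $\theta=0$, Lehner's
formula identifies the infimum of the cost with the upper spectral edge of
$M(x)$ plus a free semicircular element of covariance $\Omega_x$. This motivates
the definition, but we do not use it.

\begin{lemma}[Attainment and size]\label{lem:attain}
The minimum cost over all feasible triples is attained, and it is at most
$\lambda_{\max}(\E F)+2\sqrt{K\sigma^2+\theta m}$.
\end{lemma}
\begin{proof}
At $x=0$ and $Z=zI$ we can take $\lambda=\lambda_{\max}(\E F)+z^{-1}+Kz\sigma^2$.
Optimizing the cost over $z>0$ gives the bound.

Feasibility implies $\lambda\ge-\max_x\|M(x)\|$. Hence $\lambda$ and $\Tr Z$ are
bounded on each sublevel set of the cost. By \eqref{eq:feasible}, $Z^{-1}$ is
bounded there too. The sublevel sets are therefore compact.
\end{proof}

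\subsection{Outward comparison}
Fix a minimizing triple $(x,Z,\lambda)$ with as few live coordinates as
possible, and let $\cJ$ be its live set. We shall show that $\cJ$ is empty.
Suppose that it is not. From now on, sums over coordinates run over $\cJ$. Write
$c_i,c_i',c_i''$ for the profile and its derivatives at $x_i$, and put
\[
 q_i=\Tr(B_iZ)>0,\qquad g_i=K^2q_i^2/\omega_i,\qquad \Gamma=\sum_ig_i>0 .
\]

\begin{lemma}[Probe bounds]\label{lem:probes}
For every $i\in\cJ$,
\begin{equation}\label{eq:probes}
 g_i<1,\qquad |c_i'|q_i\le\sqrt{g_i},\qquad
 c_iq_i^2\le g_i/K,\qquad c_ic_i''q_i^2=-g_i .
\end{equation}
\end{lemma}
\begin{proof}
Move $x_i$ to a nearest endpoint, keeping $Z$ and $\lambda$. Since $M$ is affine
in $x_i$, its change is at most $(1-|x_i|)B_i$. The source decreases by
$c_iq_iB_i$. If $c_iq_i\ge1-|x_i|$, the new triple is a minimizer with fewer
live coordinates, which is impossible. Therefore
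\[
 K\sqrt{\omega_i}\,q_i<1-|x_i|\le\omega_i,
\]
and so $g_i<1$. The other relations follow from $c_i=K\omega_i^{1/2}$,
$c_i'=-Kx_i\omega_i^{-1/2}$, and $c_i''=-K\omega_i^{-3/2}$.
\end{proof}

\section{Differentiating along the constraint}\label{sec:differentiate}

\subsection{The multiplier and balanced variables}
For fixed $x$, minimizing the cost is a convex program in $(Z,\lambda)$, because
inversion is operator convex. It is strictly feasible for large $\lambda$. The
Karush--Kuhn--Tucker conditions \cite[Section~5.9]{bv} give a multiplier
$S\succeq0$ of trace one. It is orthogonal to the slack in \eqref{eq:feasible}
and satisfies
\begin{equation}\label{eq:kkt}
 Z^{-1}SZ^{-1}=\theta I+\Omega_x(S).
\end{equation}
This equation forces $S\succ0$. Consequently \eqref{eq:feasible} holds with
equality. Define
\[
 p_i=\Tr(B_iS)>0,\qquad P=Z^{-1/2}SZ^{-1/2},\qquad D_i=Z^{1/2}B_iZ^{1/2},
\]
\[
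 G_i=Z^{1/2}\,\partial_iM(x)\,Z^{1/2}+c_i'q_iD_i .
\]
Then $\Tr D_i=q_i$ and $\Tr(PD_i)=p_i$. Equation~\eqref{eq:kkt} becomes
\begin{equation}\label{eq:fixed}
 P=\theta Z+\sum_ic_ip_iD_i .
\end{equation}
Lemmas~\ref{lem:center} and~\ref{lem:probes} give
$-2D_i\preceq G_i\preceq2D_i$.

\subsection{The second variation}
Let $W$ be the matrix of Lemma~\ref{lem:center} for this $S$, restricted to
$\cJ$.

\begin{lemma}[Second-order condition]\label{lem:second}
For each $h\in\R^{\cJ}$ there is a unique Hermitian $Y$ with
\begin{equation}\label{eq:response}
 Y=\sum_ih_iG_i+\sum_ic_i\Tr(D_iY)D_i .
\end{equation}
It satisfies
\begin{equation}\label{eq:second}
 0\le\sum_ic_i''p_iq_ih_i^2+2\Tr(PY^2)
       +2\sum_ic_i'p_ih_i\Tr(D_iY)+h^TWh .
\end{equation}
\end{lemma}
\begin{proof}
The map $\mathcal T(Y)=\sum_ic_i\Tr(D_iY)D_i$ preserves positivity. By
\eqref{eq:fixed}, $\mathcal T(P)\preceq(1-\eta)P$ for some $\eta>0$. Every
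Hermitian matrix lies between two multiples of $P$, so $\mathcal T^j\to0$. Thus
$\mathrm{id}-\mathcal T$ is invertible, which proves the first claim.

The derivative of $Z\mapsto Z^{-1}+\Omega_x(Z)$ in the direction
$Z^{1/2}YZ^{1/2}$ is $-Z^{-1/2}(Y-\mathcal TY)Z^{-1/2}$. It is therefore
invertible. For small $t$, the implicit function theorem gives a smooth curve
$Z(t)\succ0$ with $Z(0)=Z$ and
\begin{equation}\label{eq:curve}
 M(x+th)+Z(t)^{-1}+\Omega_{x+th}(Z(t))=\lambda I .
\end{equation}
Dots will denote derivatives at $t=0$. Differentiating \eqref{eq:curve} once
shows that $\dot Z=Z^{1/2}YZ^{1/2}$, with $Y$ as in \eqref{eq:response}.
Differentiating twice gives
\begin{align*}
 Z^{-1}\ddot ZZ^{-1}-\Omega_x(\ddot Z)
 ={}&\sum_{i,j}h_ih_j\,\partial_i\partial_jM+2Z^{-1/2}Y^2Z^{-1/2}\\
 &+\sum_i\bigl(c_i''q_ih_i^2+2c_i'h_i\Tr(D_iY)\bigr)B_i .
\end{align*}
Take the trace against $S$. By \eqref{eq:kkt}, the left side becomes
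$\theta\Tr\ddot Z$. The right side becomes that of \eqref{eq:second}. The
triples $(x+th,Z(t),\lambda)$ are feasible, so $\Tr Z(t)$ has a local minimum at
zero. Hence $\Tr\ddot Z\ge0$.
\end{proof}

\section{A curvature estimate for nonlinear centers}\label{sec:curvature}
We now contradict \eqref{eq:second} by averaging over directions.

\subsection{Compatible pairs}
Put $\alpha_i=(c_iq_i/p_i)^{1/2}$. For $v,w\in\R^{\cJ}$ and Hermitian $Y$,
define
\[
 \mathcal Y(v,w)=\sum_i\alpha_i(v_iG_i+w_iD_i),\qquad
 (\mathcal AY)_i=\frac{c_i}{\alpha_i}\Tr(D_iY).
\]
Call $(v,w)$ \emph{compatible} if $w=\mathcal A\mathcal Y(v,w)$. For such a
pair, $h_i=\alpha_iv_i$ and $Y=\mathcal Y(v,w)$ solve \eqref{eq:response}, and
$\Tr(D_iY)=\alpha_iw_i/c_i$. Let $\widehat W_{ij}=\alpha_i\alpha_jW_{ij}$. Using
the last relation in \eqref{eq:probes}, we can rewrite \eqref{eq:second} as
\begin{equation}\label{eq:Q}
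 0\le-\sum_ig_iv_i^2+2\Tr(PY^2)+2\sum_ic_i'q_iv_iw_i+v^T\widehat Wv .
\end{equation}

Let $\Pi$ be the orthogonal projection of $\R^{\cJ}\oplus\R^{\cJ}$ onto the
compatible pairs. From now on $(v,w)$ is a centered Gaussian vector with
covariance $\Pi$. Put $Y=\mathcal Y(v,w)$ and $\Sigma=\E vv^T$. Then
$0\preceq\Sigma\preceq I$.

\begin{lemma}[The covariance is nearly isotropic]\label{lem:cov}
Each of the four quantities
\[
 \E\Tr(PY^2),\qquad \E\|w\|_2^2,\qquad \Tr(I-\Sigma),\qquad
 \|I-\Sigma\|_{\rm HS}^2
\]
is at most $\Gamma/16$.
\end{lemma}
\begin{proof}
Write $G_i=D_i^{1/2}RD_i^{1/2}$ with $R$ Hermitian and $\|R\|\le2$. Since
$\|D_i\|\le q_i$, we get $G_i^2\preceq4q_iD_i$. Also $D_i^2\preceq q_iD_i$. The
quadratic form $\Tr(P\mathcal Y(v,w)^2)$ is positive semidefinite and
$\Pi\preceq I$. Its expectation is therefore at most its trace:
\[
 \E\Tr(PY^2)\le\sum_i\alpha_i^2\bigl(\Tr(PG_i^2)+\Tr(PD_i^2)\bigr)
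 \le5\sum_ic_iq_i^2\le\frac{5\Gamma}K=\frac\Gamma{16}.
\]
Cauchy--Schwarz gives $\Tr(D_iY)^2\le q_i\Tr(D_iY^2)$. By \eqref{eq:fixed},
\[
 \|w\|_2^2=\sum_i\frac{c_ip_i}{q_i}\Tr(D_iY)^2
 \le\sum_ic_ip_i\Tr(D_iY^2)\le\Tr(PY^2).
\]
This proves the second bound. Compatibility imposes $|\cJ|$ linear equations on
$2|\cJ|$ unknowns, so $\Tr\Sigma+\E\|w\|_2^2=\Tr\Pi\ge|\cJ|$. This proves the
third. The fourth follows from $0\preceq I-\Sigma\preceq I$.
\end{proof}

\subsection{The curvature of the center}
\begin{lemma}[Nonlinear contribution]\label{lem:nonlinear}
We have $\E[v^T\widehat Wv]\le\Gamma/4$.
\end{lemma}
\begin{proof}
The scaling $\alpha_i$ lets us attach $\omega_j$ to the $i$th probe and
$\omega_i$ to the $j$th. The inequality $2ab\le a^2+b^2$, the symmetry of $W$,
and \eqref{eq:bessel} then give
\begin{align*}
 \|\widehat W\|_{\rm HS}^2
 &=K^2\sum_{i,j}W_{ij}^2\,\frac{\sqrt{\omega_j}\,q_i}{p_i}\,
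                          \frac{\sqrt{\omega_i}\,q_j}{p_j}\\
 &\le K^2\sum_i\frac{q_i^2}{p_i^2}\sum_j\omega_jW_{ij}^2
 \le K^2\sum_iq_i^2\le\Gamma .
\end{align*}
The matrix $\widehat W$ has zero diagonal. Hence
\[
 \E[v^T\widehat Wv]=\Tr\bigl(\widehat W(\Sigma-I)\bigr)
 \le\|\widehat W\|_{\rm HS}\,\|I-\Sigma\|_{\rm HS}\le\Gamma/4 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:signs}]
Take expectations in \eqref{eq:Q}. Since $g_i<1$, the first term contributes at
most
\[
 -\Gamma+\Tr(I-\Sigma)\le-15\Gamma/16 .
\]
The second contributes at most $\Gamma/8$. By \eqref{eq:probes} and
Cauchy--Schwarz, the third contributes at most
\[
 2\Bigl(\sum_ig_i\Sigma_{ii}\Bigr)^{1/2}\bigl(\E\|w\|_2^2\bigr)^{1/2}\le\Gamma/2 .
\]
The fourth contributes at most $\Gamma/4$. The total is at most $-\Gamma/16<0$,
which contradicts \eqref{eq:Q}. Thus $\cJ$ is empty, and $x$ is a sign vector.

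Feasibility and Lemma~\ref{lem:attain} now give
\[
 \lambda_{\max}(F(x))\le\lambda\le\lambda_{\max}(\E F)+2\sqrt{80\sigma^2+\theta m}.
\]
There are finitely many sign vectors, so we may let $\theta\downarrow0$. Since
$2\sqrt{80}<18$, this proves (i). For (ii), apply (i) to
$(F-\E F)\oplus(\E F-F)$ with the matrices $B_i\oplus B_i$. This multiplies
$\sigma$ by $\sqrt2$, and $18\sqrt2<26$.
\end{proof}

\section{Shrinking lists}\label{sec:lists}
A \emph{list system of size $N$} is a tuple $\Lambda=(\Lambda_1,\ldots,\Lambda_n)$,
where $\Lambda_i$ consists of $N$ possible values of $X_i$. Repetitions are
allowed and count as different entries. Under $\E_\Lambda$, each variable is
drawn independently and uniformly from its list. As $N\to\infty$, list systems
approximate the original distributions.

If $N$ is even, divide each list into pairs and attach a sign to each pair. A
sign vector $s$ selects one entry from every pair, giving a system $\Lambda(s)$
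of size $N/2$. Different lists use different signs. For every function $F$ of
the variables, the average over uniform signs therefore satisfies
\begin{equation}\label{eq:mean}
 \E_s\,\E_{\Lambda(s)}F=\E_\Lambda F .
\end{equation}

\subsection{Bounded differences}
\begin{proof}[Proof of Theorem~\ref{thm:bd}]
Put $\sigma^2=\|\sum_i\Tr(B_i)B_i\|$, and let $\Lambda$ have size $N=2^t$ with
$t\ge1$. Changing one sign in list $i$ changes $\E_{\Lambda(s)}F$ by at most
$(2/N)B_i$. Each list has $N/2$ pairs. Proposition~\ref{prop:signs}(ii) thus
applies with variance parameter $\sigma^2/(2N)$. By \eqref{eq:mean}, some $s$
satisfies
\[
 \|\E_{\Lambda(s)}F-\E_\Lambda F\|\le26\sigma/\sqrt{2N}.
\]
Repeat until every list has one entry. The total error is at most
$26\sigma\sum_{j\ge1}2^{-(j+1)/2}\le45\sigma$. Finally let the initial systems
converge to the original distributions. Some outcome recurs infinitely often,
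and it has the required bound.
\end{proof}

\subsection{The local lemma}
The worst-case differences of $\sum_eY_e$ can be much larger than the
expectations in Theorem~\ref{thm:local}. We therefore discard a few expensive
entries before each halving. To keep track of which entries are expensive, put
\[
 \widetilde Y_e=Y_e\oplus\Tr(Y_e)\diag(\mathbf 1_{V_e}),\qquad
 \Delta(\Lambda)=\Bigl\|\sum_e\E_\Lambda\widetilde Y_e\Bigr\|.
\]
The second block has order $n$. Its $i$th diagonal entry shows that
\begin{equation}\label{eq:load}
 \sum_{e:\ i\in V_e}\E_\Lambda\Tr\widetilde Y_e\le(k+1)\Delta(\Lambda).
\end{equation}
Set $A=40k2^k$ and $N_0=(5A)^3$.

\begin{lemma}[One halving]\label{lem:halve}
Let $\Lambda$ have size $N\ge N_0$. There is a system $\Lambda''$ of sublists,
of common size between $1$ and $N/2$, such that
\[
 \Delta(\Lambda'')\le(1+AN^{-1/3})\,\Delta(\Lambda).
\]
\end{lemma}
\begin{proof}
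Write $\Delta=\Delta(\Lambda)$. For an entry $a$ of $\Lambda_i$, define
\[
 B_{i,a}=\sum_{e:\ i\in V_e}
 \E_\Lambda\bigl[\widetilde Y_e\,\mathbf 1\{\text{entry $a$ is drawn from }\Lambda_i\}\bigr].
\]
Then $\sum_{i,a}B_{i,a}\preceq k\Delta I$. By \eqref{eq:load},
$\sum_a\Tr B_{i,a}\le(k+1)\Delta$ for each $i$.

Let $N'$ be the largest even integer not exceeding $N-N^{2/3}$. In each list
keep $N'$ entries with the smallest values of $\Tr B_{i,a}$, and call the result
$\Lambda'$. At least $N^{2/3}$ entries were discarded from each list. Hence every
kept entry satisfies
\[
 \Tr B_{i,a}\le(k+1)\Delta N^{-2/3}.
\]
Also $N'\ge N-2N^{2/3}$, so
\[
 \gamma:=(N/N')^k\le1+4kN^{-1/3}\le2 .
\]

Pair the entries of $\Lambda'$ and put
$F(s)=\sum_e\E_{\Lambda'(s)}\widetilde Y_e$. Passing from $\Lambda$ to
$\Lambda'$ multiplies the probability of a configuration on $V_e$ by at most
$\gamma$. Positivity and \eqref{eq:mean} give
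$\lambda_{\max}(\E F)\le\gamma\Delta$.

Passing from $\Lambda$ to $\Lambda'(s)$ multiplies such a probability by at most
$2^k\gamma\le2^{k+1}$. Changing the sign of a pair $\{a,b\}$ in list $i$ removes
the positive terms that use one of these entries and adds those that use the
other. The hypothesis of Proposition~\ref{prop:signs} therefore holds with the
matrix $2^k(B_{i,a}+B_{i,b})$ for this pair. Its variance parameter satisfies
\[
 \sigma^2\le2^{k+1}(k+1)\Delta N^{-2/3}\cdot2^kk\Delta
 \le\bigl(2^{k+1}k\Delta N^{-1/3}\bigr)^2 .
\]
Part (i) of that proposition gives an $s$ with
\[
 \|F(s)\|\le\bigl(1+(4k+36k2^k)N^{-1/3}\bigr)\Delta .
\]
Take $\Lambda''=\Lambda'(s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
If $\delta=0$, all the $Y_e$ vanish. Otherwise the hypotheses let us choose a
list system with $\Delta\le1.1\delta$. Apply Lemma~\ref{lem:halve} until its
size $N$ is less than $N_0$. The size drops by a factor of at least two each
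time, so the product of the losses is at most
\[
 \exp\Bigl(AN_0^{-1/3}\sum_{j\ge0}2^{-j/3}\Bigr)\le\exp(1).
\]
The final system $\Lambda$ thus has $\Delta(\Lambda)\le3\delta$. Choose any entry
from each of its lists. The chosen configuration on $V_e$ has probability at
least $N_0^{-k}$, so $Y_e\preceq N_0^k\,\E_\Lambda Y_e$ at this outcome. Summing
gives $\|\sum_eY_e\|\le3N_0^k\delta=C_k\delta$.
\end{proof}

\section{Layers and the paving theorem}\label{sec:layers}
The following theorem assumes no bound on degrees. A rank condition takes its
place.

\begin{theorem}[Sparse positive sums]\label{thm:sparse}
Let $\mathcal E$ be a finite family of nonempty subsets of a finite set $V$,
each of size at most $k$. Let $L=\sum_{e\in\mathcal E}L_e$ with $L_e\succeq0$,
and suppose that for some $D\ge1$,
\[
 \rank\sum_{e\subseteq T}L_e\le D|T|\qquad\text{for all }T\subseteq V .
\]
Let $(X_u)_{u\in V}$ be independent, and let the event $\mathcal B_e$ depend only
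on $(X_u)_{u\in e}$. Assume that for every $u\in e$, the event has conditional
probability at most $p$ given any values of the variables in $e\setminus\{u\}$.
Then some outcome satisfies
\[
 \sum_{e:\ \mathcal B_e\text{ occurs}}L_e\preceq96\,kC_kDp\,L .
\]
\end{theorem}

We work on the range of $L$ and put $A_e=L^{-1/2}L_eL^{-1/2}$, so that
$\sum_eA_e=I$. For $T\subseteq V$, let $P(T)$ be the orthogonal projection onto
the range of $\sum_{e\subseteq T}A_e$. Define the load of $u$ on this subspace
by
\[
 \ell(u,T)=\sum_{e\ni u}\Tr\bigl(P(T)A_e\bigr).
\]
The load increases with $T$, and
\begin{equation}\label{eq:total}
 \sum_{u\in V}\ell(u,T)\le k\Tr P(T)\le kD|T| .
\end{equation}

\subsection{Assigning heights}
\begin{lemma}[Geometric decay of loads]\label{lem:heights}
There is a function $\rho:V\to\{0,1,2,\ldots\}$ such that the sets
$T_j=\{u:\rho(u)\ge j\}$ satisfy
\begin{equation}\label{eq:heights}
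 \ell(u,T_j)\le16kD\cdot4^{\rho(u)-j}\qquad
 \text{for all $u\in V$ and }j\ge\rho(u).
\end{equation}
\end{lemma}
\begin{proof}
Start with $\rho=0$. While some vertex violates \eqref{eq:heights}, raise the
height of one such vertex by one. The sets $T_j$ only grow. We claim that
$|T_j|\le8^{-j}|V|$ for every $j$ at all times. The claim bounds the heights, so
it implies that the procedure stops.

Suppose the claim holds just before a vertex is raised from $s$ to $s+1$. Only
$T_{s+1}$ changes. Every member $u$ of the new $T_{s+1}$ was raised from $s$ to
$s+1$, either now or earlier. At that moment it satisfied
\[
 \ell(u,T_j)>16kD\cdot4^{s-j}\qquad\text{for some }j\ge s .
\]
By monotonicity, the same inequality holds for the sets just before the present
step. Using \eqref{eq:total}, the number of such vertices is at most
\[
 \sum_{j\ge s}\frac{4^{j-s}|T_j|}{16}
 \le\frac{8^{-s}|V|}{16}\sum_{j\ge s}2^{s-j}=8^{-s-1}|V| .
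\]
This proves the claim.
\end{proof}

\subsection{A budget for each layer}
Fix these heights and put $P_j=P(T_j)$. The projections decrease from $P_0=I$ to
zero. Let $\mathcal E_s$ consist of the sets $e$ whose lowest vertex has height
$s$. For $e\in\mathcal E_s$ we have $e\subseteq T_s$, so $A_e$ is supported on
the range of $P_s$. Define
\[
 R_s=\sum_{j\ge s}2^{s-j}(P_j-P_{j+1}),\qquad
 N_s=R_s+\sum_{e\in\mathcal E_s}A_e .
\]
Both matrices are supported on the range of $P_s$ and are positive definite
there. Their inverses are taken on that range.

\begin{lemma}[Summable budgets]\label{lem:budgets}
We have $\sum_sN_s\preceq3I$. Every vertex $u$ of height $s$ satisfies
\[
 \sum_{e\in\mathcal E_s:\ u\in e}\Tr(N_s^{-1}A_e)\le32kD .
\]
\end{lemma}
\begin{proof}
The projections $P_j-P_{j+1}$ are mutually orthogonal and sum to $I$. Each has
total coefficient less than two in $\sum_sR_s$. The families $\mathcal E_s$
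partition $\mathcal E$, so the first claim follows. Next,
\[
 N_s^{-1}\preceq R_s^{-1}=\sum_{j\ge s}2^{j-s}(P_j-P_{j+1})
 \preceq\sum_{j\ge s}2^{j-s}P_j .
\]
By \eqref{eq:heights}, the sum in the second claim is at most
\[
 \sum_{j\ge s}2^{j-s}\ell(u,T_j)\le16kD\sum_{j\ge s}2^{s-j}=32kD .\qedhere
\]
\end{proof}

\subsection{Completing the coloring}
\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
We assign values in decreasing order of height. Suppose that all variables of
height greater than $s$ have been fixed. For $e\in\mathcal E_s$, put
\[
 Y_e=\mathbf 1_{\mathcal B_e}\,N_s^{-1/2}A_eN_s^{-1/2}.
\]
This is a function of at most $k$ variables of height $s$. The set $e$ contains
a vertex of that height, so $\mathcal B_e$ has probability at most $p$, whatever
values were fixed earlier. Thus $\|\sum_{e\in\mathcal E_s}\E Y_e\|\le p$. By
Lemma~\ref{lem:budgets}, the expected trace load of each variable is at most
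$32kDp$. Theorem~\ref{thm:local} gives values at height $s$ for which
\[
 \sum_{e\in\mathcal E_s:\ \mathcal B_e\text{ occurs}}A_e\preceq32\,kC_kDp\,N_s .
\]
Later assignments do not affect these events. Sum over $s$, use
$\sum_sN_s\preceq3I$, and conjugate by $L^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal E$ be the edge set and let $L_e$ be the weighted Laplacian of the
edge $e$. The matrix $\sum_{e\subseteq T}L_e$ is supported on the coordinates in
$T$, so the rank condition holds with $D=1$. Let $X_u$ be uniform on the list of
$u$, and let $\mathcal B_{uv}$ be the event $X_u=X_v$. Given the color of either
endpoint, this event has probability at most $1/r$. Theorem~\ref{thm:sparse}
with $k=2$ gives the result, with $C=192\,C_2<10^{22}$. Equal lists give the
partition statement.
\end{proof}

\end{document}
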